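\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\nk}{\Bbbk}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\essmin}{essmin}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk-intro}{Remark}

\title[DMM conjecture in higher dimension]{On the dynamical Manin--Mumford conjecture for polynomial maps in higher dimension}
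\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the dynamical Manin--Mumford and Bogomolov conjectures for all subvarieties under regular polynomial skew products of any dimension. For hypersurfaces, we prove them for every polynomial map whose leading part is $(z_1^d,\dots,z_N^d)$ for some choice of weights. The Manin--Mumford statements hold over any algebraically closed field of characteristic $0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $f$ be a polarized endomorphism of a projective variety in characteristic zero, so that $f^*L\simeq L^d$ for some ample line bundle $L$ and some $d\ge2$. The dynamical Manin--Mumford conjecture of S.-W. Zhang~\cite{Zh} predicts that \emph{an irreducible subvariety in which preperiodic points are Zariski dense is itself preperiodic}. Over $\Qb$, the dynamical Bogomolov conjecture asks for the same conclusion when points of arbitrarily small canonical height are dense. Elliptic curves with complex multiplication provide counterexamples~\cite{GTZ}, and the problem is to determine the maps for which these statements hold.

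Outside algebraic groups, complete answers in arbitrary dimension are rare. Ghioca, Nguyen and Ye~\cite{GNY} treated split maps of $(\P^1)^N$, for which a uniform version is now available~\cite{JY}. There are also results for lifts of Frobenius~\cite{Xi} and for very general endomorphisms~\cite{Fa}. In the plane, Dujardin, Favre and Ruggiero~\cite{DFR} proved the conjecture for regular polynomial maps and for curves having a point at infinity that is not eventually superattracting. The remaining case led them to the local study~\cite{DFR2}. Recent related work concerns the sparsity of special subvarieties in families~\cite{GT}, H\'enon maps~\cite{GZ}, and families of plane skew products~\cite{NZ}.

The purpose of this paper is to settle both conjectures for polynomial skew products. No restriction is placed on the dimension, the codimension, or the dynamics at infinity.

\medskip

Let $\nk$ be an algebraically closed field of characteristic zero, and let $d\ge2$. We call a polynomial map $f=(f_1,\dots,f_N)$ of $\A^N_\nk$ a \emph{skew product} of degree $d$ if
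\[
f_i=z_i^d+\sum_{j=1}^d a_{i,j}(z_1,\dots,z_{i-1})\,z_i^{d-j}\qquad(1\le i\le N),
\]
where the $a_{i,j}$ are arbitrary polynomials. More generally, $f$ is \emph{monic} of degree $d$ if there are positive weights $\la=(\la_1,\dots,\la_N)$ such that
\[
\deg_\la(f_i-z_i^d)<d\la_i\qquad(1\le i\le N).
\]
Such weights are called \emph{admissible}. Skew products are monic, as one sees by taking $\la_1\ll\dots\ll\la_N$. So is every map with $\deg(f_i-z_i^d)<d$, and such a map need not preserve any fibration. Monic maps extend to polarized endomorphisms of weighted projective spaces.

\begin{introthm}\label{thm:skew}
Let $f$ be a skew product of $\A^N_\nk$. An irreducible subvariety containing a Zariski dense set of preperiodic points is preperiodic.
\end{introthm}

\begin{introthm}\label{thm:hyp}
Let $f$ be a monic map of $\A^N_\nk$. An irreducible hypersurface containing a Zariski dense set of preperiodic points is preperiodic.
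\end{introthm}

\begin{rmk-intro}
Over $\Qb$ we prove the Bogomolov form of both results, see Theorem~\ref{thm:bogo}.
\end{rmk-intro}

\begin{introcor}\label{cor:proj}
Let $f=[F_0:\dots:F_N]$ be an endomorphism of $\P^N_\nk$ of degree $d\ge2$. The dynamical Manin--Mumford conjecture, and the dynamical Bogomolov conjecture if $\nk=\Qb$, hold
\begin{enumerate}
\item for all subvarieties, if $F_i\in\nk[x_0,\dots,x_i]$ for every $i$;
\item for all hypersurfaces, if $f$ has a complete flag of totally invariant linear subspaces.
\end{enumerate}
\end{introcor}

Here is an outline of the proof over $\Qb$. By induction on $N$, Theorem~\ref{thm:skew} reduces to a hypersurface $Z$ in $X=Y\times\A^1$, with $Y$ invariant. In Theorem~\ref{thm:hyp} we put $X=\A^N$. Section~\ref{sec:heights} provides two arithmetic facts. The first is a variant of the identity $\int_C g\,dd^cg=0$ from~\cite{DFR}. The second is that, if $Z$ is not preperiodic, the canonical measures of the hypersurfaces $f^n(Z)$ converge to that of $X$.

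In Section~\ref{sec:charts} we construct open subsets of $X$ on which $f$ is conjugate to a power map, and show that $Z$ is preperiodic as soon as it meets one of them. Turning a relation between Green functions into a monomial relation between B\"ottcher coordinates is a familiar step, see for instance~\cite{BD,GZ}.

The main case is therefore the one where every $f^n(Z)$ avoids these open sets. It is here that the superattracting phenomena of~\cite{DFR2} can occur. In Section~\ref{sec:Qbar} we bypass their local analysis. A rescaling at infinity produces a polynomial $q$ in one variable that is not conjugate to $w^d$. It also turns the sheets of $f^n(Z)$ into a probability measure $\eta_n$ on $\C$ with a \emph{bounded} number of atoms. Equidistribution takes place on the filled Julia set, far from infinity. We show that it nevertheless forces the holomorphic moments of $\eta_n$ to converge to those of the equilibrium measure of $q$. This is possible only when $q$ is conjugate to $w^d$.

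Section~\ref{sec:spec} treats arbitrary fields, by specializing a counterexample over $\nk$ to a counterexample to the Bogomolov statement over $\Qb$.

\begin{rmk-intro}
We do not treat subvarieties of codimension at least two for monic maps other than skew products. Nor does the method reach arbitrary regular polynomial maps, since it relies on total ramification along a flag at infinity.
\end{rmk-intro}

\section{Dynamical heights}\label{sec:heights}

Until Section~\ref{sec:spec}, maps and varieties are defined over $\Qb\subset\C$, and $f$ is monic of degree $d$. We write $Z_n=f^n(Z)$. We use the standard theory of Monge--Amp\`ere operators of continuous plurisubharmonic (psh) functions, for which we refer to~\cite{GuZe}.

\subsection{Green functions and small subvarieties}
Fix integral admissible weights $\la$. Then $f$ extends to a finite polarized endomorphism of $\P_\la=\P(1,\la_1,\dots,\la_N)$. For a place $v$ of a number field of definition, set
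\[
\|z\|_v=\max\{1,|z_1|_v^{1/\la_1},\dots,|z_N|_v^{1/\la_N}\}.
\]
If $A_v\ge1$ bounds the coefficients of $f$ at $v$, then
\begin{equation}\label{eq:growth}
\big|\log\|f(z)\|_v-d\log\|z\|_v\big|\le C(\log A_v+\epsilon_v).
\end{equation}
Here $\epsilon_v=1$ if $v$ is Archimedean and $\epsilon_v=0$ otherwise, and $C$ depends only on $\la$ and $d$. Hence $G_v=\lim d^{-n}\log\|f^n\|_v$ exists and is continuous. We write $G$ for the Green function at the chosen complex place, and $T=dd^cG$. The function $G$ is proper on $\C^N$, and $T$ extends to $\P_\la$ with continuous local potentials.

Summing the $G_v$ gives the canonical height $h_f\ge0$, which vanishes exactly at preperiodic points. If $h$ is the Weil height, then
\[
h_f\circ f=d\,h_f,\qquad C^{-1}h-C\le h_f\le Ch+C.
\]
An irreducible subvariety $Z\subset\A^N$ is \emph{small} if $\{h_f\le\eps\}$ is Zariski dense in $Z$ for every $\eps>0$. The two displayed properties show that this notion does not depend on $\la$, and is unchanged by iterating $f$ or by a polynomial conjugacy. They also show that it is preserved by $f$ and by equivariant projections.

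\subsection{Heights of subvarieties}
For an irreducible $V\subset\P^s$ of dimension $r$, let $h(V)\ge0$ be its unnormalized height for the standard metrics on $\mathcal O(1)$. We extend $h$ linearly to cycles. Zhang's inequalities~\cite[Theorem~1.10]{Zh} compare it with the essential minimum of the Weil height:
\begin{equation}\label{eq:zhang}
\frac{h(V)}{(r+1)\deg V}\le\essmin_V(h)\le\frac{h(V)}{\deg V}.
\end{equation}
If the coordinate $x_i$ does not vanish identically on $V$, then~\cite{CLT}
\begin{equation}\label{eq:induct}
h(V)=h(V\cdot\operatorname{div}x_i)+\sum_v n_v\int_{V_v^{\rm an}}\log\frac{\max_j|x_j|_v}{|x_i|_v}\;c_1(\overline{\mathcal O(1)})_v^r,
\end{equation}
where $n_v>0$ are the normalized local degrees. All terms on the right are non-negative.

\begin{lem}\label{lem:northcott}
Let $Z$ be small of dimension $r$. If $f^n\colon Z\to Z_n$ has degree at least $d^{nr}$ for all $n$, then $Z$ is preperiodic.
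\end{lem}

\begin{proof}
In $\P_\la$ we have $\deg(f^n|_Z)\deg Z_n=d^{nr}\deg Z$, so the degrees of the $Z_n$ are bounded. By B\'ezout's theorem, degrees in $\P_\la$ and in $\P^N$ are comparable. Since $Z_n$ is small, \eqref{eq:zhang} shows that $h(Z_n)$ is bounded. All the $Z_n$ are defined over one number field, so Northcott's theorem for Chow forms leaves finitely many possibilities.
\end{proof}

\subsection{Equidistribution}
For an irreducible $Z$ of dimension $r$, let $\mu_Z$ be the probability measure proportional to $T^r\wedge[Z]$. It gives no mass to proper subvarieties. If $f(Z)=Z$, then $f|_Z$ has degree $d^r$ and $(f|_Z)^*\mu_Z=d^r\mu_Z$.

We use Yuan's theorem~\cite[Theorem~3.1]{Yu} in the following form. Consider a projective variety with an ample semipositive adelic line bundle whose height is non-negative. The Galois orbits of any generic sequence of points with height tending to $0$ converge to the normalized curvature measure.

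\begin{prop}\label{prop:equi}
Let $Z$ be small.
\begin{enumerate}
\item The measure $\mu_Z$ is supported on the compact set $\{G=0\}$.
\item If $Z$ is a non-preperiodic hypersurface of an irreducible variety $X=f(X)$, then $\mu_{Z_n}\to\mu_X$.
\item Suppose that $f$ is a skew product, and let $\pi$ forget the last coordinate. If $\pi$ restricts to a generically finite map of degree $D$ from $Z$ to $Y=\overline{\pi(Z)}$, then $\mu_Z=D^{-1}(\pi|_Z)^*\mu_Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a generic sequence in $Z$ with $h_f\to0$. Its Galois orbits converge to $\mu_Z$, and the averages of $G$ over them tend to $0$ because all $G_v$ are non-negative. This proves (1).

For (2), enumerate the proper subvarieties of $X$. Pick $x_n\in Z_n$ with $h_f(x_n)<1/n$ whose Galois orbit is within $1/n$ of $\mu_{Z_n}$, for a metric defining weak convergence. We may also require $x_n$ to avoid those among the first $n$ subvarieties that do not contain $Z_n$. The $Z_n$ are distinct hypersurfaces, so $(x_n)$ is generic in $X$, and its Galois orbits converge to $\mu_X$.

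For (3), let $\la'=(\la_1,\dots,\la_{N-1})$, and let $T'$ be the Green current of the base map. Apply Yuan's theorem to the closure of $Z$ in $\P_\la\times\P_{\la'}$. It shows that $(T+m\pi^*T')^{\dim Z}\wedge[Z]$ is proportional to $\mu_Z$ for every integer $m\ge1$. Let $m\to\infty$.
\end{proof}

\subsection{A vanishing property}

\begin{prop}\label{prop:vanish}
Let $Z$ be small of dimension $r\ge1$. Let $u_1,\dots,u_s$ be Laurent monomials in coordinates that vanish identically on no $Z_m$, and set
\[
\phi_m=d^{-m}\log\max\{1,|u_1\circ f^m|,\dots,|u_s\circ f^m|\}.
\]
Then $\int\phi_m(dd^c\phi_m)^r=O(d^{-m})$, the integral being taken over the part of $Z(\C)$ where these functions are regular.
\end{prop}

\begin{proof}
Let $V_m\subset\P^s$ be the closure of $(u_1,\dots,u_s)(Z_m)$. If $\dim V_m<r$, the measure vanishes. Otherwise let $e_m$ be the degree of $Z\dashrightarrow V_m$. This map is given by polynomials of degree $O(d^m)$, so $e_m\deg V_m=O(d^{mr})$.

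Since $Z_m$ is small, $\essmin_{V_m}(h)$ is bounded. By~\eqref{eq:zhang}, $h(V_m)=O(\deg V_m)$. Keeping one term in~\eqref{eq:induct} and pulling back to $Z$, we get
\[
d^{m(r+1)}\int\phi_m(dd^c\phi_m)^r\le C\,e_m\,h(V_m)=O(d^{mr}).\qedhere
\]
\end{proof}

\section{B\"ottcher charts and local rigidity}\label{sec:charts}

\subsection{Small hypersurfaces in a chart}
Products, powers and exponentials of vectors are taken coordinatewise. For $\beta\in(\C^*)^k$ we put $\Log\beta=(\log|\beta_i|)_i$. For $\gamma\in\Q^k$ we put $|\beta^\gamma|=e^{\ip\gamma{\Log\beta}}$.

Let $X=f(X)$ be irreducible of dimension $k$. Let $\Omega\subset\R^k$ be a non-empty open convex set with $t\Omega\subset\Omega$ for $t\ge1$, and let $\cU=\Log^{-1}(\Omega)$. A \emph{B\"ottcher chart} is a holomorphic open embedding $\Psi\colon\cU\to X_{\rm reg}(\C)$ such that:
\begin{itemize}
\item[(B1)] $f(\Psi(\beta))=\Psi(\beta^d)$;
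\item[(B2)] for $k$ of the coordinates $z_i$, there are linearly independent $\alpha_i\in\Q^k$ with $\log|z_i\circ\Psi|=\ip{\alpha_i}{\Log\beta}+O(1)$.
\end{itemize}

We shall twice use the following fact. Suppose that $(t,x_1,\dots,x_{k-1})$ are local holomorphic coordinates and that $\phi=\Re t+\max\{0,\Re x_1,\dots,\Re x_{k-1}\}$, up to a constant. Then
\begin{equation}\label{eq:rays}
(dd^c\phi)^{k-1}=c\int_{a\in i\R^{k-1}}[x=a]\,da,\qquad c>0.
\end{equation}
This is the logarithmic form of the fact that the equilibrium measure of the unit polydisk is the Haar measure of the torus.

\begin{thm}\label{thm:escape}
A small hypersurface $Z\subset X$ meeting the image of a B\"ottcher chart is preperiodic.
\end{thm}

\begin{proof}
The case $k=1$ is clear, so let $k\ge2$. Put $W=\Psi^{-1}(Z)$, a closed analytic hypersurface of $\cU$. For $\xi_1,\dots,\xi_k\in\R^k$ set
\[
\phi(\beta)=\max\{0,\ip{\xi_1}{\Log\beta},\dots,\ip{\xi_k}{\Log\beta}\}.
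\]
If the $\xi_j$ are rational, choose $M\ge1$ with $M\xi_j\in\sum\Z\alpha_i$. By (B1) and (B2), $M\phi$ is the uniform limit of functions $\phi_m\circ\Psi$ as in Proposition~\ref{prop:vanish}. Hence
\begin{equation}\label{eq:vanish}
\phi\,(dd^c\phi)^{k-1}\wedge[W]=0.
\end{equation}
By continuity this holds for all real $\xi_j$.

Near a smooth point, $W$ is a graph over $k-1$ coordinates, so some coordinate projection of $\Log W$ to $\R^{k-1}$ has non-empty interior. We can thus choose $\beta_0\in W$ such that $y_0=\Log\beta_0$ lies in no rational subspace of codimension two. In particular $y_0\ne0$. Take for $(\xi_j)$ a basis with $\ip{\xi_j}{y_0}=1$ for all $j$.

Write $\beta=\beta_0e^s$. Then \eqref{eq:rays} applies near $\beta_0$, with $t=\ip{\xi_k}s$ and $x_j=\ip{\xi_j-\xi_k}s$. If $W$ did not contain the germ $\{x=0\}$, the map $x\colon(W,\beta_0)\to(\C^{k-1},0)$ would be finite and open. The measure $(dd^c\phi)^{k-1}\wedge[W]$ would then charge every neighborhood of $\beta_0$. As $\phi(\beta_0)=1$, this contradicts~\eqref{eq:vanish}.

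The germ $\{x=0\}$ is $\{s\in\C y_0\}$. By analytic continuation, $\beta_0e^{i\theta y_0}\in W$ for all real $\theta$. Taking closures, we find that $W$ contains $\beta_0\mathbb T$, where $\mathbb T$ is a compact subtorus of dimension at least $k-1$. This is a totally real submanifold, so it lies in no analytic set of dimension $k-2$. Therefore $\Psi(\beta_0\mathbb T)$ is Zariski dense in $Z$. On this set $f^n$ is at least $d^{n(k-1)}$-to-one, and Lemma~\ref{lem:northcott} applies.
\end{proof}

\subsection{The chart of a monic map}
Let $\mathcal A\subset\Z^N$ be the set of exponents occurring in the Laurent polynomials $f_i/z_i^d-1$. For $R\ge0$ put
\[
\Omega_R=\{y\in\R^N:\ \ip\alpha y<-R\text{ for all }\alpha\in\mathcal A\}.
\]
The admissible weights are the positive vectors of the cone $\Omega_0$.

\begin{lem}\label{lem:chart}
For large $R$, there is a B\"ottcher chart $\Psi$ of $\A^N$ defined on $\Log^{-1}(\Omega_R)$ with the following properties.
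\begin{enumerate}
\item If $y\in\Omega_0$, then $e^{-ty}\Psi(e^{ty}\beta)\to\beta$ locally uniformly on $(\C^*)^N$ as $t\to+\infty$.
\item If $y\in\overline{\Omega_0}$, then $e^{-dty}f(e^{ty}z)$ converges to a monic map $\bar f$, and $e^{-ty}\Psi(e^{ty}\beta)$ converges to the chart $\bar\Psi$ of $\bar f$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow B\"ottcher's construction. In the coordinates $z=e^s$, on the tube over $\Omega_R$, the map $f$ becomes $F(s)=ds+\eps(s)$, where $|\eps(s)|\le C\max_{\alpha\in\mathcal A}e^{\ip\alpha{\Re s}}$. For large $R$ this tube is invariant, and $F$ decreases each $\ip\alpha{\Re s}$. Put
\[
H=\lim d^{-n}F^n=\mathrm{id}+\sum_{n\ge0}d^{-n-1}\eps\circ F^n.
\]
Then $H\circ F=dH$, the map $H$ commutes with translations by $2\pi i\Z^N$, and $H-\mathrm{id}$ obeys the same bound as $\eps$.

By Cauchy's estimates, $\|DH-I\|\le1/2$ on the convex tube over $\Omega_{R+1}$. So $H$ is injective there, and its image contains the tube over $\Omega_{R+2}$. We set $\Psi(e^s)=\exp H^{-1}(s)$. The bound on $H-\mathrm{id}$ gives (B2) and (1). Termwise convergence of the series for $H(s+ty)-ty$ gives (2).
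\end{proof}

\subsection{Charts for skew products}
We write the last step of a skew product as
\begin{equation}\label{eq:skew}
f(x,w)=\Big(g(x),\ w^d+\sum_{j=1}^da_j(x)w^{d-j}\Big).
\end{equation}
The next lemma is the usual fibered B\"ottcher construction, compare~\cite{Ue}.

\begin{lem}\label{lem:fiber}
Let $\Psi\colon\cU\to Y$ be a B\"ottcher chart for $g$. Let $\gamma$ be a rational vector with $|a_j\circ\Psi|\le C|\beta^\gamma|^j$ on $\cU$ for all $j$. For large $R$, the variety $Y\times\A^1$ has a B\"ottcher chart
\[
(\beta,b)\longmapsto(\Psi(\beta),\psi(\beta,b)),\qquad\beta\in\cU,\quad|b|>R|\beta^\gamma|,
\]
with $|\psi/b-1|\le1/2$. Its image contains all $(\Psi(\beta),w)$ with $|w|>2R|\beta^\gamma|$.
\end{lem}

\begin{proof}
The region $\{|w|>R|\beta^\gamma|\}$ is invariant for large $R$. On it the map is $(\beta,w)\mapsto(\beta^d,w^d(1+O(|\beta^\gamma/w|)))$. Apply the previous proof to the variable $\log w$, with $\beta$ as a parameter.
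\end{proof}

To pass to subvarieties we use convergent Puiseux series in several variables, in the spirit of~\cite{Mc}. Fix $y_*\in\R^r$ with $\Q$-linearly independent coordinates. A \emph{sector} is a set $\Log^{-1}(ty_*+\sigma)$, where $t>0$ and $\sigma$ is an open convex cone containing $y_*$. A holomorphic function $u$ on a sector is \emph{tame} if $\log|u|\le C(1+\|\Log\beta\|)$.

By Cauchy's estimates, the Laurent exponents of a tame function satisfy $\ip\alpha y\le C\|y\|$ for $y\in\sigma$. Only finitely many of them have $\ip\alpha{y_*}$ above a given bound, and these values are distinct. Hence, if $u\neq0$, on a smaller sector we have
\[
u=c\,\beta^\alpha\big(1+O(e^{-\eps\|\Log\beta\|})\big),\qquad c\ne0,\quad\eps>0.
\]
We set $\lc(u)=c$ and $\deg u=\ip\alpha{y_*}$. In particular, germs of tame functions form a field.

\begin{prop}\label{prop:tame}
Let $Y$ be an irreducible invariant subvariety of positive dimension for a skew product. After passing to an iterate, $Y$ has a B\"ottcher chart on a sector whose coordinates are tame.
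\end{prop}

\begin{proof}
We argue by induction on the ambient dimension. Let $Y'$ be the closure of the projection of $Y$ forgetting the last coordinate $w$. If $Y'$ is a point, this is the classical theorem of B\"ottcher. Otherwise let $\Psi'$ be a chart of $Y'$ as in the statement. Every rational function on $Y'$ pulls back to a tame germ.

If $Y=Y'\times\A^1$, Lemma~\ref{lem:fiber} applies on a smaller sector, for any $\gamma$ with $\ip\gamma{y_*}$ large. We restrict the resulting chart to a sector around $(y_*,\tau)$, with $\tau$ large and generic.

Suppose now that $Y\to Y'$ is generically finite. Shrink the sector so that the minimal polynomial of $w$ has holomorphic coefficients and nowhere vanishing discriminant. Its roots $\omega(s)$ are holomorphic functions of $s=\log\beta$, with $\log|\omega|\le C(1+\|\Re s\|)$, and they take pairwise distinct values. The formula
\[
f(\Psi'(e^s),\omega(s))=(\Psi'(e^{ds}),\omega^+(ds))
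\]
defines a self-map $\omega\mapsto\omega^+$ of this finite set of roots. After passing to an iterate, some root $\omega$ is fixed.

The stabilizer of $\omega$ in $2\pi i\Z^r$ is a sublattice of finite index. The map $s\mapsto(\Psi'(e^s),\omega(s))$ is an open embedding modulo this sublattice. A basis of the sublattice identifies the quotient with a sector, and we obtain the required chart.
\end{proof}

\section{Proof of Theorems~\ref{thm:skew} and~\ref{thm:hyp} when $\nk=\Qb$}\label{sec:Qbar}

Preperiodic points have height zero, so the following statement is stronger than what is needed.

\begin{thm}\label{thm:bogo}
Let $f$ be a monic map over $\Qb$, and let $Z\subset\A^N$ be small. If $f$ is a skew product, or if $Z$ is a hypersurface, then $Z$ is preperiodic.
\end{thm}

Both cases end with the same lemma, an elementary relative of Lopes's theorem~\cite{Lo}. For a polynomial $q$ in one variable, $\mu_q$ denotes its equilibrium measure.

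\begin{lem}\label{lem:moments}
Let $q\in\C[w]$ be monic of degree $d\ge2$. Let $\eta_n$ be probability measures, each supported on at most $M$ points of a fixed disk. If $\int w^jd\eta_n\to\int w^jd\mu_q$ for all $j\ge1$, then $q=(w-c)^d+c$ for some $c\in\C$.
\end{lem}

\begin{proof}
A limit $\eta$ of the $\eta_n$ is finitely supported and has the same moments as $\mu_q$. The trace of a polynomial under $q$ is a polynomial, and $d^{-1}q^*\mu_q=\mu_q$. So $d^{-1}q^*\eta$ has these moments as well. Finitely supported measures are determined by their moments, hence $d^{-1}q^*\eta=\eta$.

The support of $\eta$ is thus a finite totally invariant subset of $\C$. The exceptional set of $q$ has at most two points, one of which is $\infty$. So the support is a single point $c$, and $q^{-1}(c)=\{c\}$.
\end{proof}

\subsection{When $f$ is a skew product}\label{ss:skew}
We use induction on $N$, the case $N=1$ being trivial. Write $f$ as in~\eqref{eq:skew}, and let $\pi(x,w)=x$. The variety $Y=\overline{\pi(Z)}$ is small, hence preperiodic. Replacing $f$ by an iterate and $Z$ by an image, we may assume that $g(Y)=Y$.

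If $Y$ is a point, we are in the case $N=1$. If $Z=Y\times\A^1$, it is invariant. So we assume that $r=\dim Y=\dim Z\ge1$, and suppose for a contradiction that $Z$ is not preperiodic. Put $X=Y\times\A^1$.

Conjugating by $w\mapsto w+a_1/d$, we may assume that $a_1=0$. Let $\Psi\colon\cU\to Y$ be given by Proposition~\ref{prop:tame}. We define $\deg u$ and $\lc(u)$ for $u\in\C(Y)$ through $u\circ\Psi$. The finite map $g^m|_Y$ has degree $d^{mr}$, and $\Psi$ is injective with image in the smooth locus. Therefore
\begin{equation}\label{eq:total}
(g^m|_Y)^{-1}\big(\Psi(\beta^{d^m})\big)=\{\Psi(\zeta\beta):\ \zeta^{d^m}=1\}.
\end{equation}

If all the $a_j$ vanish on $Y$, then $(\beta,b)\mapsto(\Psi(\beta),b)$ is a chart on $\cU\times\C^*$. By Theorem~\ref{thm:escape}, $Z$ must then be $Y\times\{0\}$, which is invariant. So the $a_j$ do not all vanish, and we can write
\[
\rho:=\max_j\frac{\deg a_j}j=\ip\gamma{y_*},\qquad\gamma\in\Q^r.
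\]
After shrinking $\cU$, Lemma~\ref{lem:fiber} applies with this $\gamma$. No $Z_n$ meets the resulting chart. Hence there is a constant $C$, \emph{independent of $n$}, such that
\begin{equation}\label{eq:bounded}
\beta\in\cU,\quad(\Psi(\beta),w)\in Z_n\quad\Longrightarrow\quad|w|\le C|\beta^\gamma|.
\end{equation}

\subsubsection*{Step 1: rescaling at infinity}
For $u\in\C(Y)$ with $\deg u\le j\rho$, set
\[
\ell_j(u)=\lim_{t\to+\infty}e^{-j\ip\gamma s}\,u(\Psi(e^s)),\qquad s=ty_*+i\theta.
\]
This limit is independent of $\theta\in\R^r$ and linear in $u$. It equals $\lc(u)$ if $\deg u=j\rho$, and $0$ otherwise. Along the same rays, the rescaled fiber maps converge to
\[
q(w)=w^d+\sum_{j=2}^d\ell_j(a_j)\,w^{d-j}.
\]
By the definition of $\rho$ we have $q\ne w^d$. Since $q$ has no term of degree $d-1$, it is not of the form $(w-c)^d+c$.

Let $w^{D_n}+\sum_j c_{j,n}w^{D_n-j}$ be the minimal polynomial of $w|_{Z_n}$ over $\C(Y)$. Let $p_{j,n}\in\C(Y)$ be the mean of the $j$-th powers of its roots. By~\eqref{eq:bounded}, $c_{j,n}$ and $p_{j,n}$ have degree at most $j\rho$. Let $\eta_n$ be the probability measure on the roots, counted with multiplicity, of
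\[
E_n(w)=w^{D_n}+\sum_j\ell_j(c_{j,n})\,w^{D_n-j}.
\]
These roots are the limits of the rescaled sheets of $Z_n$. They lie in the disk of radius $C$, and
\begin{equation}\label{eq:eta}
\int w^jd\eta_n=\ell_j(p_{j,n}).
\end{equation}

We claim that $\eta_n$ has a bounded number of atoms. Let $e$ be the least common denominator of $\gamma$. Then $\ell_j(a_j)=0$ unless $e\mid j$, so $q(w)^e=\tilde q(w^e)$ for a polynomial $\tilde q$. Let $\Sigma_n$ be the set of $e$-th powers of the roots of $E_n$.

By~\eqref{eq:total}, each point of $Z_{n+1}$ above $\Psi(\exp(dty_*))$ is the image of a point of $Z_n$ above $\Psi(\exp s)$, where $s=ty_*+2\pi i\nu/d$ and $\nu\in\{0,\dots,d-1\}^r$. Rescaling and letting $t\to\infty$, we see that each root of $E_{n+1}$ has the form $\exp(2\pi i\ip\gamma\nu)\,q(w)$, with $w$ a root of $E_n$. So $\Sigma_{n+1}\subset\tilde q(\Sigma_n)$, and $\eta_n$ has at most $eD_0$ atoms.

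\subsubsection*{Step 2: equidistribution of the power sums}
Fix $j\ge1$, and choose $m$ with $d^m>j$. Write $f^m(x,w)=(g^m(x),f^m_x(w))$. By Newton's identities, the mean of $w^j$ over the solutions of $f^m_x(w)=c$ is a polynomial $p_j(x)$ that does not depend on $c$.

The same holds for $q^m$, and in that case the mean equals $\int w^jd\mu_q$ because $\mu_q$ is balanced. As the rescalings of $f_x^m$ converge to $q^m$, we get
\begin{equation}\label{eq:muq}
\deg p_j\le j\rho,\qquad\ell_j(p_j)=\int w^jd\mu_q.
\end{equation}

Let $\chi$ be a continuous function on $Y$. Since $\mu_X$ is balanced, $\int\chi\,w^jd\mu_X=\int\chi\,p_j\,d\mu_X$. Proposition~\ref{prop:equi} gives $\pi_*\mu_X=\mu_Y$, and
\[
\int\chi\,p_{j,n}\,d\mu_Y=\int\chi\,w^jd\mu_{Z_n}\longrightarrow\int\chi\,p_j\,d\mu_Y.
\]
It also shows that $(p_{j,n})_n$ is bounded in $L^\infty(\mu_Y)$. Therefore
\begin{equation}\label{eq:weak}
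p_{j,n}\to p_j\quad\text{weakly in }L^1(\mu_Y).
\end{equation}

\subsubsection*{Step 3: from the Julia set to infinity}
The functions $p_{j,n}$ may have poles, so they need not lie in a finite-dimensional space. The following inequality compensates for this.

\begin{lem}\label{lem:jensen}
If $u\neq0$ is a linear combination of $p_j$ and the $p_{j,n}$, then $|\lc(u)|\le\int|u|\,d\mu_Y$.
\end{lem}

Let us finish the argument before proving the lemma. It shows that $\ell_j$ is bounded for the $L^1(\mu_Y)$ norm on the span of these functions. By the Hahn--Banach theorem and~\eqref{eq:weak}, $\ell_j(p_{j,n})\to\ell_j(p_j)$. In view of~\eqref{eq:eta} and~\eqref{eq:muq}, Lemma~\ref{lem:moments} gives $q=(w-c)^d+c$. This contradicts Step~1.\qed

\begin{proof}[Proof of Lemma~\ref{lem:jensen}]
Let $\mathcal K\subset\cU$ be compact. Suppose that $(x,w)\in Z_n$ and $g^m(x)\in\Psi(\mathcal K)$. By~\eqref{eq:bounded}, applied to $Z_{n+m}$, the point $f^m(x,w)$ lies in a fixed compact set. So $G(x,w)$ is bounded, and hence so is $(x,w)$. Consequently, outside a fixed proper subvariety of $Y$, the function $u$ is bounded on $(g^m|_Y)^{-1}\Psi(\mathcal K)$, uniformly in $m$.

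Consider the norm $N_m(x)=\prod_{g^m(x')=x}u(x')$, a rational function on $Y$. We have just seen that the meromorphic function $N_m\circ\Psi$ is locally bounded. It is therefore holomorphic on all of $\cU$.

Fix $t_0$ such that $\Log^{-1}(t_0y_*)\subset\cU$. For $t\ge t_0$, let $\nu_t$ be the image under $\Psi$ of the Haar measure of $\Log^{-1}(ty_*)$. The function $J(t)=\int\log|N_m|\,d\nu_t$ is convex. For large $t$, \eqref{eq:total} gives
\[
d^{-mr}J(t)=\int\log|u|\,d\nu_{t/d^m}=\log|\lc(u)|+td^{-m}\deg u+o(1).
\]
A convex function lies above its asymptote. With $\mu_m=d^{-mr}(g^m|_Y)^*\nu_{t_0}$, we obtain
\[
\log|\lc(u)|+t_0d^{-m}\deg u\le\int\log|u|\,d\mu_m\le\log\int|u|\,d\mu_m.
\]

On a smooth projective model of $Y$, the map $g$ has topological degree $d^r$, which exceeds its other dynamical degrees. By Guedj's theorem~\cite[Theorem~3.1]{Gue}, the preimages of every point outside a pluripolar set equidistribute towards its equilibrium measure, which is $\mu_Y$. Since $\nu_{t_0}$ does not charge pluripolar sets, $\mu_m\to\mu_Y$.

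Finally, $u$ is bounded $\mu_m$-almost everywhere, uniformly in $m$, and is continuous outside a closed $\mu_Y$-null set. So $\int|u|\,d\mu_m\to\int|u|\,d\mu_Y$, and the lemma follows.
\end{proof}

\subsection{When $Z$ is a hypersurface}
Now $f$ is any monic map of $\A^N$, with $N\ge2$. Suppose that $Z$ is not preperiodic, and let $Q_n$ be an irreducible equation of $Z_n$. Let $\Psi\colon\cU\to\C^N$ be the chart of Lemma~\ref{lem:chart}. By Theorem~\ref{thm:escape}, $Q_n\circ\Psi$ has no zeros.

For $y\in\Omega_0$, Lemma~\ref{lem:chart}(1) and Hurwitz's theorem show that the part of $Q_n$ of top $y$-degree has no zeros on $(\C^*)^N$. So it is a monomial. Since $\Omega_0$ is connected, this monomial does not depend on $y$, and we normalize it to be $z^{a_n}$. Applying Lemma~\ref{lem:chart}(1) again, we get
\begin{equation}\label{eq:hn}
Q_n\circ\Psi=\beta^{a_n}\exp h_n,
\end{equation}
where $h_n$ is holomorphic on $\cU$, and its Laurent exponents satisfy $\ip\alpha y<0$ for all $y\in\Omega_0$. We write $|a_n|$ for the sum of the entries of $a_n$.

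In the absence of a fibration, an energy estimate takes the place of Lemma~\ref{lem:jensen}.

\begin{prop}\label{prop:energy}
The functions $h_n/|a_n|$ tend to $0$ locally uniformly on $\cU$.
\end{prop}

\begin{proof}
Fix integral admissible weights $\la$, and put $D_n=\ip{a_n}\la$ and $\phi_n=D_n^{-1}\log|Q_n|-G$. We pull everything back by the quotient map $\P^N\to\P_\la$, which is \'etale over the torus, and keep the same notation. Then $T^N$ is the probability measure $\mu_{\A^N}$, the function $\phi_n$ is $T$-psh, and Proposition~\ref{prop:equi} gives
\begin{equation}\label{eq:conv}
(T+dd^c\phi_n)\wedge T^{N-1}=\mu_{Z_n}\longrightarrow T^N.
\end{equation}

Near $\Log^{-1}(t\la)$, for $t$ large, we have $G\circ\Psi=\max_i\la_i^{-1}\log|\beta_i|$. So $\phi_n\circ\Psi=\Re h_n/D_n$ on each of these tori, where it has mean zero. The Haar measure of such a torus integrates every quasi-psh function. It follows that $(\phi_n)$ is relatively compact in $L^1$, see~\cite[Chapter~8]{GuZe}.

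Take a subsequence along which $a_n/D_n$ converges and $\phi_n$ converges to a $T$-psh function $\phi$. On $\Psi(\cU)$ the functions $\phi_n+G$ are pluriharmonic, so the convergence is locally uniform there. Hence $h_n/D_n$ converges to a holomorphic function $h$, and it is enough to prove that $h=0$.

Since $T$ has continuous potentials, \eqref{eq:conv} gives $dd^c\phi\wedge T^{N-1}=0$. Choose continuous $T$-psh functions $\psi_m$ decreasing to $\phi$. Integration by parts gives $\int\phi\,dd^c\psi_m\wedge T^{N-1}=0$. Using $\phi\le\psi_m$ and $dd^c\psi_m\ge-T$, we obtain
\[
\int d\psi_m\wedge d^c\psi_m\wedge T^{N-1}=\int(\phi-\psi_m)\,dd^c\psi_m\wedge T^{N-1}\le\int(\psi_m-\phi)\,T^N\longrightarrow0.
\]
On $\Psi(\cU)$ the convergence $\psi_m\to\phi$ is locally uniform by Dini's theorem. So $d\phi\wedge d^c\phi\wedge T^{N-1}=0$ there.

By~\eqref{eq:rays}, near the tori above, $T^{N-1}$ is an average of the currents of integration over the curves $\tau\mapsto\Psi(\zeta e^{\tau\la})$, where $|\zeta_i|=1$. The restriction of $\phi$ to these curves is $\Re h$. Hence $h$ is constant along them. All its Laurent exponents satisfy $\ip\alpha\la<0$, so $h=0$.
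\end{proof}

After reordering the variables, the last entry $b_n$ of $a_n$ satisfies $b_n\ge|a_n|/N$ for all $n$ in an infinite set $\mathcal N$. Write $z=(x,w)$. Fix admissible weights $(\la',\la_N)$ such that the entries of $\la'$ are $\Q$-linearly independent. We have
\[
f_N=w^d+\sum_{j=1}^d c_j(x)\,w^{d-j},\qquad\rho:=\max_j\frac{\deg_{\la'}c_j}j\in\{-\infty\}\cup[0,\la_N).
\]
Lowering the weight of $w$ preserves the inequalities imposed by $f_1,\dots,f_{N-1}$. So $(\la',\tau)\in\Omega_0$ whenever $\rho<\tau\le\la_N$.

Consider the changes of variable $w\mapsto w+P(x)$ with $\deg_{\la'}P<\la_N$. They preserve the admissibility of $(\la',\la_N)$, as well as the monomials $z^{a_n}$. Only finitely many values of $\rho$ can occur, and we choose coordinates in which $\rho$ is minimal. From now on $\Psi$ and $h_n$ refer to these coordinates.

If $\rho=-\infty$, then $f_N=w^d$. Letting $\tau\to-\infty$ shows that $w^{b_n}$ divides $Q_n$. So $Z_n=\{w=0\}$ for $n\in\mathcal N$, which is impossible because this hyperplane is invariant.

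Thus $\rho=\ip\gamma{\la'}$ with $\gamma\in\Q^{N-1}$, and $\bar\la=(\la',\rho)$ belongs to $\overline{\Omega_0}$. The rescaling limit of $f$ in the direction $\bar\la$ is
\[
\bar f(x,w)=\big(x^d,\ x^{d\gamma}q(w/x^\gamma)\big),
\]
where $q\ne w^d$ is monic of degree $d$. As in \S\ref{ss:skew}, $q(w)^e=\tilde q(w^e)$, with $e$ the denominator of $\gamma$.

Suppose that $q=(w-c)^d+c$. Then $c\ne0$, so $x^\gamma$ is the leading monomial of $c_1$. The change of variable $w\mapsto w-cx^\gamma$ conjugates $\bar f$ to the power map, and hence lowers $\rho$. By minimality, $q$ is not of this form.

The monomial $z^{a_n}$ is leading for $(\la',\tau)$ with $\tau$ slightly above $\rho$. Writing $a_n=(a_n',b_n)$, we deduce that the part of $Q_n$ of top $\bar\la$-degree is
\[
\bar Q_n=x^{a_n'+b_n\gamma}\,E_n(w/x^\gamma),
\]
where $E_n$ is monic of degree $b_n$. For $n\in\mathcal N$, let $\eta_n$ be the probability measure on its roots.

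For $t\ge0$, the maps $e^{-dt\bar\la}f(e^{t\bar\la}z)$ are monic with bounded coefficients, hence uniformly proper. They send $e^{-t\bar\la}Z_n$ onto $e^{-dt\bar\la}Z_{n+1}$. In the limit, $\{\bar Q_{n+1}=0\}\subset\bar f(\{\bar Q_n=0\})$. With $\Sigma_n$ defined as in \S\ref{ss:skew}, this gives $\Sigma_{n+1}\subset\tilde q(\Sigma_n)$. So $\eta_n$ has a bounded number of atoms.

It remains to compute the moments. Rescaling~\eqref{eq:hn} in the direction $\bar\la$ and using Lemma~\ref{lem:chart}(2), we get
\[
\bar Q_n\circ\bar\Psi=\beta^{a_n}\exp\bar h_n,
\]
where $\bar h_n$ collects the terms of $h_n$ whose exponent is orthogonal to $\bar\la$. This is an average of $h_n$ over a compact subtorus. By Proposition~\ref{prop:energy}, $\bar h_n/b_n\to0$ locally uniformly along $\mathcal N$.

Let $\psi_q$ be the inverse B\"ottcher coordinate of $q$, so that $\bar\Psi(x,x^\gamma\xi)=(x,x^\gamma\psi_q(\xi))$. Fix a large $t$. We take $x=e^{t\la'}$, and let $\xi$ run over the circle $\Gamma$ of radius $e^{t(\la_N-\rho)}$. Then $(x,x^\gamma\xi)\in\cU$, and
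\[
E_n(\psi_q(\xi))=\xi^{b_n}\exp\bar h_n(x,x^\gamma\xi).
\]
By the argument principle, all the roots of $E_n$ lie inside the fixed Jordan curve $\psi_q(\Gamma)$. Moreover, along $\mathcal N$,
\[
\int w^jd\eta_n=\frac1{2\pi i}\int_\Gamma\psi_q^j\Big(\frac{d\xi}\xi+\frac{d\bar h_n}{b_n}\Big)\longrightarrow\frac1{2\pi i}\int_\Gamma\psi_q^j\,\frac{d\xi}\xi=\int w^jd\mu_q.
\]
Lemma~\ref{lem:moments} now gives $q=(w-c)^d+c$, which we have excluded. This completes the proof of Theorem~\ref{thm:bogo}.\qed

\section{Proof of Theorems~\ref{thm:skew} and~\ref{thm:hyp} for arbitrary $\nk$}\label{sec:spec}

The specialization argument of~\cite{DFR} controls collisions between preperiodic points. Theorem~\ref{thm:bogo} spares us this, since it only requires the specialized variety to be small. Specialization preserves skew products and dimensions. So Theorems~\ref{thm:skew} and~\ref{thm:hyp} follow from the next result.

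\begin{prop}\label{prop:spec}
Let $f$ be a monic map over $\nk$. Let $Z$ be an irreducible non-preperiodic subvariety with a Zariski dense set of preperiodic points. Then $(f,Z)$ has a specialization $(f_b,Z_b)$ over $\Qb$ in which $Z_b$ is irreducible of the same dimension, small, and not preperiodic.
\end{prop}

Put $r=\dim Z$. Let $X$ be a component of maximal dimension of the Zariski closure of $\bigcup Z_n$. Then $\dim X>r$, the variety $X$ is preperiodic, and the $Z_n$ contained in $X$ are dense in $X$.

Choose a smooth irreducible affine variety $B$ over $\Qb$ such that $f$, $Z$ and $X$ are defined over $K=\Qb(B)\subset\nk$. We may assume that $s=\dim B\ge1$. Shrink $B$ so that the coefficients of $f$ are regular, and so that the closures of $Z$ and $X$ in $\P_\la\times B$ are flat over $B$, with integral fibers not contained in the divisor at infinity. Let $\mathcal Z$ be the closure of $Z$ in $\A^N\times B$, and fix any $b\in B(\Qb)$. The proposition follows from the two lemmas below.

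\begin{lem}
The variety $Z_b$ is small for $f_b$.
\end{lem}

\begin{proof}
Choose regular functions $t=(t_1,\dots,t_s)$ on $B$ that are local parameters at $b$. Consider the generically finite maps
\[
\Theta_n\colon\mathcal Z\to\A^{N+s}\subset\P^{N+s},\qquad(z,b')\longmapsto\big(f_{b'}^n(z),\,t(b')^{d^n}\big).
\]
They are given by polynomials of degree $O(d^n)$, as one sees by giving the coordinates of $B$ a small positive weight. Hence the cycle $\Theta_{n*}\mathcal Z$, closed up in $\P^{N+s}$, has degree $O(d^{n(r+s)})$.

The closure in $\mathcal Z$ of a preperiodic point of $Z$ dominates $B$. Therefore the pairs $(z,b')$ with $z$ preperiodic for $f_{b'}$ and all $t_i(b')$ roots of unity are Zariski dense in $\mathcal Z$. As $t$ is generically finite, such points $b'$ have bounded height on a dense open subset of $B$. By~\eqref{eq:growth}, the preperiodic points of the corresponding maps $f_{b'}$ have uniformly bounded height. So the image of $\Theta_n$ has bounded essential minimum, and~\eqref{eq:zhang} gives
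\[
h(\Theta_{n*}\mathcal Z)=O(d^{n(r+s)}).
\]

The map $\mathcal Z\to B$ is smooth at the generic point of $Z_b$. Let $W_i$ be the component of $\{t_1=\dots=t_i=0\}\subset\mathcal Z$ containing $Z_b$, so that $W_0=\mathcal Z$ and $W_s=Z_b$. The divisor of $t_i^{d^n}$ on $W_{i-1}$ contains $d^nW_i$. By~\eqref{eq:induct} and the projection formula,
\[
h(\Theta_{n*}W_{i-1})\ge d^n\,h(\Theta_{n*}W_i).
\]
It follows that $h\big((f_b^n)_*Z_b\big)=O(d^{nr})$.

This last cycle has degree at least $cd^{nr}$ for some $c>0$. So \eqref{eq:zhang} bounds the essential minimum of the Weil height on $f_b^n(Z_b)$, independently of $n$. The essential minimum of $h_{f_b}$ on $Z_b$ is thus $O(d^{-n})$ for every $n$, hence zero.
\end{proof}

\begin{lem}
The variety $Z_b$ is not preperiodic under $f_b$.
\end{lem}

\begin{proof}
Suppose it is. Since $\dim X_b>r$, some $P\in\Qb[z]$ vanishes on every $f^n_b(Z_b)$ but not on $X_b$. As $Z_b$ is reduced, $P\circ f^n$ belongs to the ideal $\mathfrak m_b\mathcal O(\mathcal Z)$ for all $n$.

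Let $|\cdot|_v=\exp(-\operatorname{ord}_b)$. This is the place of $K$ attached to the exceptional divisor of the blow-up of $b$. The coefficients of $f$ are $v$-integral, so by~\eqref{eq:growth} all preperiodic points are integral at every extension of $v$. Hence $|P|_v\le\exp(-1)$ at all conjugates of all preperiodic points of every $Z_n$. Among these points we can choose a sequence that is generic in $X$.

These points have canonical height zero over the function field $K$, and so does the preperiodic variety $X$. By Gubler's equidistribution theorem~\cite[Theorem~1.1]{Gub}, their Galois orbits converge to the canonical measure on the Berkovich space of $X$ at $v$. Since $f$ has good reduction at $v$, this measure is the Dirac mass at the point reducing to the generic point of $X_b$. There $|P|_v=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proj}]
In case (1), the coefficient of $x_i^d$ in $F_i$ is non-zero. Otherwise $F_0,\dots,F_i$ would vanish on a linear space of dimension $N-i$, on which the remaining $N-i$ forms have a common zero. So each cell $\{x_0=\dots=x_{i-1}=0,\ x_i\ne0\}$ is invariant. After a diagonal change of coordinates, $f$ acts on it as a skew product. We apply Theorems~\ref{thm:skew} and~\ref{thm:bogo} to the cell containing the generic point of the subvariety.

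In case (2), choose coordinates in which the flag is given by $\{x_0=\dots=x_i=0\}$. Total invariance lets us normalize $F_i\equiv x_i^d$ modulo $(x_0,\dots,x_{i-1})$. On $\{x_0\ne0\}$ the map is then monic for the weights $\la_i=1-\eps^i$, with $\eps>0$ small. The hyperplane at infinity is invariant, and Theorems~\ref{thm:hyp} and~\ref{thm:bogo} apply to every other irreducible hypersurface.
\end{proof}

\end{document}
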